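\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ord}{\operatorname{ord}}

\title{Lipschitz equisingularity in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Mostowski's Lipschitz triviality theorem for algebraic
varieties of any dimension in characteristic $p>0$. Generically, and after a
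Frobenius base change, every algebraic family is trivialized by a
non-archimedean isometry that preserves the leading terms of differences. It
follows that every variety has a canonical stratification, compatible with
smooth morphisms, with such a local product structure along each stratum. The
base change cannot be omitted. Nor can the trivialization be made
semialgebraic, since we show that the semialgebraic bi-Lipschitz classification
of plane curve singularities has continuous moduli in characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An equisingularity theory divides a singular variety into finitely many
nonsingular pieces and shows that, along each piece, the variety is locally a
product. In characteristic zero there are several such theories, and the product
structure can be taken topological or even bi-Lipschitz. In positive
characteristic there is a detailed theory for plane curves, see
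\cite{Campillo}, \cite{CGL}, but little is known beyond that case, see
\cite[Section 10.4]{Greuel}. In this paper we obtain a metric product structure
in positive characteristic and in every dimension.

Zariski's approach \cite{Zariski} proceeds by successive discriminants of generic
projections. For families of complex plane curves it gives bi-Lipschitz
triviality, by Pham and Teissier \cite{PT}. Parusi\'nski and P\u aunescu
\cite{PP} proved that the same holds for families of surfaces in $\C^3$. The
assumption on the characteristic is essential in Zariski's theory. As Abhyankar
\cite{Abhyankar} observed, the discriminant criterion breaks down in
characteristic $p$ already for plane curves.

Mostowski's approach \cite{Mostowski} proceeds by inequalities between tangent
spaces to the strata. It shows that every complex algebraic family is generically
bi-Lipschitz trivial, and so, in answer to a question of Siebenmann and Sullivan
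\cite{SS}, that there are no Lipschitz moduli in such families. Valette
\cite{Valette} showed that the trivializations can be taken semialgebraic. This
approach is not available in characteristic $p$ either. For instance, the surface
$z^p=ty^p$ violates Whitney's condition (a) at every point of its singular
locus.

More recently Lipschitz geometry has been recast in terms of valued fields, where
it makes sense over any ground field. Halupczok \cite{Halupczok} introduced the
\emph{risometries}, that is, the isometries preserving the leading terms of
differences, and constructed stratifications that are trivial up to risometry.
This led to the valuative Lipschitz stratifications of \cite{HY} and to the
canonical riso-stratifications of Bradley-Williams and Halupczok \cite{BWH},
which Monreal \cite{Monreal} showed to be compatible with smooth morphisms. These
existence theorems require residue characteristic zero, and the extension to
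characteristic $p$ is raised as a problem in \cite{Monreal}. The closest result
we know in residue characteristic $p$ is Temkin's description \cite{Temkin} of the
metric structure of finite morphisms of curves.

We show that the triviality theorem survives in characteristic $p$, although the
regularity conditions do not. Every family is generically trivial by a risometry
after a Frobenius base change (Theorem \ref{thm:main}), and every variety has a
canonical stratification that is trivial in this sense along the strata (Theorem
\ref{thm:strat}). On the other hand, wild ramification produces continuous moduli
for semialgebraic bi-Lipschitz equivalence, even in equisingular families of
plane curves (Theorem \ref{thm:moduli}). So the analogue of Mostowski's theorem is
true, and the analogue of Valette's theorem is false.

The proof of Theorem \ref{thm:main} uses no derivatives. As in \cite{Halupczok},
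we construct a risometry first on a stratum and then on the maximal balls in its
complement. In characteristic zero the first step relies on the fact that, in a
ball avoiding the smaller strata, a stratum is a union of almost linear graphs.
This is false in characteristic $p$. We replace it by a counting statement: in
such a ball, a given finite set of polynomials has at most $d$ systems of leading
terms on the stratum, where $d$ is the degree of the stratum. The bound does not
depend on the polynomials, and this forces a back-and-forth construction to
stabilize. The Frobenius base change then turns a H\"older estimate in the
parameter into a contraction.

We do not obtain a numerical criterion, comparable to Zariski's, that locates the
strata. Our results concern algebraic varieties and not algebroid ones, and they
say nothing new over $\C$.

\section{Set-up and statement of results}

Let $k$ be an algebraically closed field of characteristic $p>0$. By a
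\emph{valued field} we always mean an algebraically closed field $K\supset k$ with
a nontrivial valuation $|\cdot|$, of any rank, that is trivial on $k$. We write it
multiplicatively, and denote by $\OO$, $\m$, $\kappa$ the valuation ring, its
maximal ideal and the residue field. We equip $K^n$ with the maximum norm. The
field $K$ is \emph{spherically complete} if every chain of balls has a common
point. The basic example is the field of Hahn series $k((\varepsilon^{\R}))$.

For $v,v'\in K^n$ we write
\[
 v\approx v' \quad\text{if}\quad v=v' \ \text{ or }\ |v-v'|<|v|.
\]
This is an equivalence relation, and the class of $v$ is the \emph{leading term}
of $v$.

Let $t_0$ be a nonsingular closed point of a variety $T\subset\A^N_k$, and let
$s=(s_1,\dots,s_l)$ be local coordinates centered at $t_0$. By Hensel's lemma $s$
is an isometry of $\{t\in T(K);\,|t-t_0|<1\}$ onto $\m^l$. Given a power $q$ of
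$p$, we define $t(\tau)$, for $\tau\in\m^l$, by
$s(t(\tau))=\tau^q:=(\tau_1^q,\dots,\tau_l^q)$. Then
\begin{equation}\label{eq:frobenius}
 |t(\tau)-t(\tau')|=|\tau-\tau'|^q .
\end{equation}

\begin{thm}\label{thm:main}
Let $T$ be an irreducible affine variety of dimension $l$ over $k$, and let
$f_1,\dots,f_r\in k[T][x_1,\dots,x_n]$. There are a nonsingular dense open subset
$U\subset T$ and a power $q>1$ of $p$ with the following property. For every
spherically complete $K$, every $t_0\in U(k)$ and every choice of local
coordinates at $t_0$, there is a bijection
\[
 \Phi:\m^l\times\OO^n\to\m^l\times\OO^n,\qquad \Phi(\tau,x)=(\tau,\Psi(\tau,x)),
\]
such that $\Psi(0,x)=x$ and
\begin{enumerate}
\item[(i)] $\Phi(a)-\Phi(b)\approx a-b$ for all $a,b$;
\item[(ii)] $f_i(t(\tau),\Psi(\tau,x))\approx f_i(t_0,x)$ for all $i,\tau,x$.
\end{enumerate}
In particular $\Phi$ is an isometry, and it trivializes the Frobenius pull-back of
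the family of zero sets of each $f_i$.
\end{thm}

By noetherian induction, any parameter space is a finite union of pieces like $U$.

An arbitrary bi-Lipschitz bijection of ultrametric spaces carries little geometric
information, which is why we insist on (i). A map satisfying (i) acts by a
translation on the residue affine space of each closed ball. It therefore
preserves the orders of contact of arcs and the shape of a variety at every
scale, tangent cones included.

\subsection{The canonical stratification}

By a variety we mean a reduced scheme of finite type over $k$. Let $x_0$ be a
closed point of a variety $X$, and let $\OO^h_{X,x_0}$ be its henselian local
ring. The \emph{infinitesimal neighbourhood} $X_{x_0}(K)$ is the set of local
$k$-homomorphisms $\OO^h_{X,x_0}\to\OO$. It carries the distance
$|a-a'|=\max_g|g(a)-g(a')|$, where $g\in\OO^h_{X,x_0}$. If $X\subset\A^n_k$, then
$X_{x_0}(K)=X(K)\cap(x_0+\m^n)$ with the induced distance.

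\begin{defi}\label{def:trivial}
Let $X=X^d\supset\dots\supset X^j$ be closed subvarieties, and suppose that $X^j$
is nonsingular of dimension $j$ at $x_0$. The filtration is \emph{trivial along
$X^j$ at $x_0$} if there are a power $q>1$ of $p$ and functions
$s_1,\dots,s_j\in\OO^h_{X,x_0}$, restricting to local coordinates on $X^j$
centered at $x_0$, such that the following holds. For every spherically complete
$K$ there are bijections
\[
 \Psi_\tau:X_{x_0}(K)\cap s^{-1}(0)\to X_{x_0}(K)\cap s^{-1}(\tau^q),
 \qquad \tau\in\m^j,
\]
with $\Psi_0=\id$, that preserve each $X^i$ and its complement, and satisfy
\begin{equation}\label{eq:intrinsic}
 \bigl|g(\Psi_\tau(a))-g(a)-g(\Psi_{\tau'}(a'))+g(a')\bigr|
 <\max\{|\tau-\tau'|,|a-a'|\}
\end{equation}
for all $g\in\OO^h_{X,x_0}$ and all $(\tau,a)\ne(\tau',a')$.
\end{defi}

\begin{thm}\label{thm:strat}
Every variety $X$ over $k$ has a canonical filtration
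$X=X^d\supset\dots\supset X^0\supset X^{-1}=\emptyset$ by closed subvarieties such
that:
\begin{enumerate}
\item[(i)] $X^j\setminus X^{j-1}$ is empty or nonsingular of pure dimension $j$;
\item[(ii)] the filtration is trivial along $X^j$ at every closed point of
$X^j\setminus X^{j-1}$;
\item[(iii)] if $\rho:Y\to X$ is smooth of relative dimension $e$, then
$Y^{j+e}=\rho^{-1}(X^j)$ for all $j$.
\end{enumerate}
Here we put $X^j=X$ for $j\ge\dim X$.
\end{thm}

\subsection{Moduli}

A subset of $K^n$ is \emph{semialgebraic} if it is a Boolean combination of sets
$\{|g|\le|h|\}$ with $g,h\in K[x]$. A map is semialgebraic if its graph is. Fix an
integer $M>p+2$ prime to $p$. For $\lambda\in K^*$ let $C_\lambda\subset K^2$ be
the algebraic curve parameterized by
\begin{equation}\label{eq:branch}
 \gamma_\lambda(v)=\bigl(\lambda(v^p+v^{p+1}),\,v^M\bigr),
\end{equation}
and let $X_\lambda=C_1\cup C_\lambda$. If $\lambda^M\neq1$, then $X_\lambda$ has two
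branches at the origin, both with semigroup $\langle p,M\rangle$, and their
intersection number is $pM$. So these germs are all equisingular in the classical
sense.

\begin{thm}\label{thm:moduli}
Suppose that $K$ is complete of rank one. Let $\lambda,\lambda'\in K^*$ with
$\lambda^M\ne1$ and $\lambda'^M\neq1$. If there is a semialgebraic bi-Lipschitz
homeomorphism of germs $(X_\lambda,0)\to(X_{\lambda'},0)$, then
$\lambda'=\lambda^{\pm1}$.
\end{thm}

Thus, for this family, the map $\Phi$ of Theorem \ref{thm:main} cannot be
semialgebraic, however we shrink $U$ or enlarge $q$.

\subsection{Risometries}\label{ss:risometries}

By a \emph{ball} we mean an open or closed ball of positive radius. A
\emph{risometry} is a bijection $\varphi$ between two balls such that
$\varphi(x)-\varphi(y)\approx x-y$ for all $x,y$. Equivalently, the
\emph{displacement} $\delta=\varphi-\id$ is \emph{contracting}, that is,
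$|\delta(x)-\delta(y)|<|x-y|$ for $x\ne y$. Compositions and inverses of
risometries are risometries.

We shall obtain $\Phi$ from a purely metric criterion. A \emph{colouring} of a
ball is a map from it to any set. Let $B,B'$ be two coloured translates of a ball
$\bb\ni0$. For $x\in B$ and $x'\in B'$ we write $x\sim_0x'$ if $x$ and $x'$ have
the same colour. We write $x\sim_{m+1}x'$ if
\begin{itemize}
\item for every $v\in\bb$ there is $v'\approx v$ with $x+v\sim_m x'+v'$, and
\item for every $v'\in\bb$ there is $v\approx v'$ with $x+v\sim_m x'+v'$.
\end{itemize}
These are equivalence relations on the disjoint union of the coloured translates
of $\bb$. Taking $v=0$ we see that $\sim_{m+1}$ implies $\sim_m$. If
$x\sim_mx'$, then this remains true when $B$ and $B'$ are replaced by
$x+\mathfrak d$ and $x'+\mathfrak d$ for a smaller ball $\mathfrak d\ni0$.

\begin{defi}\label{def:adapted}
Let $B_0$ be a coloured ball. Let
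$B_0=S_n\supset\dots\supset S_0\supset S_{-1}=\emptyset$ be subsets, each of which
is a union of colour classes. Let $d_0,\dots,d_n$ be positive integers, and put
\begin{equation}\label{eq:depth}
 m_{n+1}=0,\qquad m_j=m_{j+1}+d_j+2 .
\end{equation}
The filtration is \emph{adapted} if, for every $j$ and every ball $B\subset B_0$
disjoint from $S_{j-1}$, the set $S_j\cap B$ is a union of at most $d_j$ sets $Y$
such that:
\begin{enumerate}
\item[(A1)] any two points of $Y$ are $\sim_{m_j}$-equivalent in the coloured ball
$B$;
\item[(A2)] every point of $B$ has a nearest point in $Y$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:criterion}
Suppose that $K$ is spherically complete. Let $B_0$ be a coloured ball with an
adapted filtration, and let $B_0'$ be any coloured translate of $B_0$. If
$x\sim_{m_0}x'$ for some $x\in B_0$ and $x'\in B_0'$, then there is a colour
preserving risometry $B_0\to B_0'$.
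\end{prop}

The proof is postponed to Section \ref{sec:criterion}.

\subsection{Notation and conventions}

If $Q$ is a set of polynomials, then $a\equiv_Qa'$ means that $g(a)\approx g(a')$
for all $g\in Q$. In that case the same elements of $Q$ vanish at $a$ and at $a'$.

We use the compactness theorem for the first order theory of valued fields, with
constants for the elements of $k$. We also use Robinson's theorem that this theory
eliminates quantifiers, see \cite[Theorem 7.1]{HHM}, through the following
standard consequences.
\begin{enumerate}
\item Definable subsets of $K^n$ are semialgebraic. Definable subsets of the value
group are finite unions of points and intervals.
\item An isomorphism between subfields of valued fields that preserves the
valuation preserves all first order formulas. In particular, every extension of
valued fields is elementary.
\end{enumerate}

Dividing the value group by a convex subgroup gives a \emph{coarsening} of the
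valuation. Non-strict inequalities persist under coarsening. If $v\approx v'$ holds
for the coarsening, then it holds for the original valuation.

\section{Leading terms of polynomials}

In this section we show that a finite configuration of points can be moved
together with the parameters, and we estimate how far it moves.

\subsection{Extension of configurations}

The first lemma is a form of quantifier elimination relative to leading terms,
see \cite{HK}, \cite{Yin}. We include a proof since we need it in characteristic
$p$.

\begin{lemma}\label{lem:extension}
Let $F\subset K$ be a subfield. Let $a,a'$ be tuples in $K$ such that
$g(a)\approx g(a')$ for all $g\in F[X]$. Then for every tuple $y$ in $K$ and every
finite set $G\subset F[X,Y]$ there is a tuple $y'$ in $K$ with
$(a,y)\equiv_G(a',y')$.
\end{lemma}

\begin{proof}
Consider the embeddings $\sigma:L\to K$ of subfields $L\subset K$ such that
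$\sigma(z)\approx z$ for all $z\in L$. By assumption, $a\mapsto a'$ defines such an
embedding of $F(a)$ over $F$. Extend it to a maximal one. We claim that then every
element of $K$ has the leading term of an element of $L$.

Suppose that $b\in K$ has degree $e\le\infty$ over $L$, and that
\begin{equation}\label{eq:nocancel}
 \Bigl|\sum_{i<e}l_ib^i\Bigr|=\max_i|l_ib^i|
\end{equation}
for all finite sums with $l_i\in L$. If $e=\infty$, put $b'=b$. If $e<\infty$,
suppose that the image under $\sigma$ of the minimal polynomial of $b$ has a root
$b'\approx b$. In both cases \eqref{eq:nocancel} gives
$\sum\sigma(l_i)b'^i\approx\sum l_ib^i$. So $b\mapsto b'$ extends $\sigma$, and
$b\in L$ by maximality.

Let $\alpha\in\kappa^*$. If $\alpha$ is transcendental over the residue field of
$L$, apply this remark to any lift $b$ of $\alpha$. Otherwise lift the minimal
polynomial of $\alpha$ to a monic polynomial $P$ over $L\cap\OO$, and apply it to
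roots $b,b'$ of $P,\sigma(P)$ with residue $\alpha$. We conclude that the residue
field of $L$ is $\kappa$.

Let now $c\in K^*$, and let $e$ be the order of $|c|$ modulo $|L^*|$. Then
$e<\infty$, for otherwise the remark applies to $b=c$. Since $L$ has residue field
$\kappa$, there is $l\in L$ with $l\approx c^e$. The polynomials $X^e-l/c^e$ and
$X^e-\sigma(l)/c^e$ both reduce to $X^e-1$. Hence there are $b\approx b'\approx c$
with $b^e=l$ and $b'^e=\sigma(l)$. The values $|b^i|$, $0\le i<e$, are distinct
modulo $|L^*|$, so the remark applies and $b\in L$. This proves the claim.

For each $g\in G$ choose $c_g\in L$ with $c_g\approx g(a,y)$. The formula
$\exists Y\bigwedge_g\,g(a,Y)\approx c_g$ is preserved by $\sigma$. Since
$\sigma(c_g)\approx c_g$, this gives $y'$.
\end{proof}

From now on $t=(t_1,\dots,t_N)$ and $x=(x_1,\dots,x_n)$.

\begin{cor}\label{cor:plus}
For every finite $Q\subset k[t,x]$ there is a finite set $Q^+$, with
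$Q\subset Q^+\subset k[t,x]$, such that the following holds in every valued field.
If $(t,x)\equiv_{Q^+}(t',x')$, then for every $v\in K^n$ there is $v'\approx v$
with $(t,x+v)\equiv_Q(t',x'+v')$.
\end{cor}

\begin{proof}
Otherwise, by compactness, there is a counterexample in which
$(t,x)\equiv_{k[t,x]}(t',x')$. Apply Lemma \ref{lem:extension} to $F=k$, $y=v$,
and the set $G$ that consists of the coordinates $Y_i$ and of the polynomials
$g(t,x+Y)$, $g\in Q$. This produces $v'$, a contradiction.
\end{proof}

We put $Q^{(0)}=Q$ and $Q^{(i+1)}=(Q^{(i)})^+$.

\subsection{H\"older dependence on the parameter}

\begin{prop}\label{prop:holder}
Let $T\subset\A^N_k$ be closed and irreducible, and let $Q\subset k[t,x]$ be
finite. There are a nonzero $g\in k[T]$ and an integer $\nu\ge1$ such that the
following holds in every valued field. If $t,t'\in T(\OO)$, $|g(t)|=1$ and
$|t-t'|<1$, then for every $x\in\OO^n$ there is $x'$ with
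\[
 (t,x)\equiv_Q(t',x'),\qquad |x-x'|^\nu\le|t-t'| .
\]
\end{prop}

\begin{proof}
The assertion becomes weaker when $g$ is replaced by a multiple and $\nu$ is
increased. Suppose that it fails for all $g$ and $\nu$. By compactness we find
$K$, points $t\ne t'$ of $T(\OO)$ with $|t-t'|<1$, and $x\in\OO^n$, such that
$|g(t)|=1$ for all nonzero $g\in k[T]$, and such that $x'$ does not exist for any
$\nu$.

Coarsen the valuation by the largest convex subgroup that does not contain
$|t-t'|$. We obtain again a valued field. An element is infinitesimal for the
coarsening if and only if some power of its original value is at most $|t-t'|$.
In particular $t-t'$ is still infinitesimal. The nonzero elements of $k[T]$ are
units at $t$, so $g(t)\approx g(t')$ holds for the coarsening, for all $g\in k[t]$.

By Lemma \ref{lem:extension} there is $x'$ such that $(t,x)\equiv_Q(t',x')$ and
$x\approx x'$, both for the coarsening. The first relation then holds for the
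original valuation. The second one gives $|x-x'|^\nu\le|t-t'|$ for some $\nu$. This
is a contradiction.
\end{proof}

\section{Varieties in balls}

The main result of this section is Proposition \ref{prop:counting}. It takes the
place of the regularity conditions on tangent spaces.

\subsection{Regular projections}

The next lemma plays a role similar to that of Mostowski's regular projections.

\begin{lemma}\label{lem:projection}
Let $V\subset K^n$ be closed and irreducible of dimension $j$, and let $B$ be a
closed ball meeting $V$. There is a surjective linear map $\pi:K^n\to K^j$, with
coefficients in $k$, such that $\pi(V\cap B)=\pi(B)$.
\end{lemma}

\begin{proof}
We may suppose that $B=\OO^n$. Let $A$ be the image of $\OO[x]$ in the coordinate
ring of $V$. It is a domain, and $A/\m A\neq0$ because $V$ meets $B$. Since $k$ is
infinite, Noether normalization gives linear forms $u=(u_1,\dots,u_{j'})$ over $k$
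such that $\kappa[u]\to A/\m A$ is finite and injective. Then $\OO[u]\to A$ is
injective too, since a relation can be scaled to have nonzero reduction. We take
$\pi=u$.

Let $u^0\in\OO^{j'}$, and let $R$ be the henselization of $\OO[u]$ at the maximal
ideal $(\m,u-u^0)$. As $\OO[u]$ is normal, $R$ is a domain, and it is flat and
algebraic over $\OO[u]$. The $R$-algebra $A\otimes_{\OO[u]}R$ is of finite type,
and its closed fibre is finite and nonempty. Since $R$ is henselian, this algebra
has a nonzero direct factor $A'$ that is finite over $R$, see
\cite[Tag 04GG]{Stacks}.

The ring $A'$ is flat over the domain $A$, so $A\to A'$ is injective. Hence $A$ is
algebraic over $\OO[u]$, and $j'=j$. Every nonzero element of $R$ divides a nonzero
element of $\OO[u]$, so $R\to A'$ is injective as well.

The ring $\OO$ is henselian, so the evaluation at $u^0$ extends to $R\to\OO$. Since
$R\subset A'$ is finite and $K$ is algebraically closed, it extends further to
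$A'\to K$. The image is integral over $\OO$, and so lies in $\OO$. The restriction
$A\to\OO$ is a point of $V\cap B$ over $u^0$.
\end{proof}

\subsection{Counting leading terms}

By a \emph{$j$-family} we mean a constructible set $S\subset\A_k^N\times\A_k^n$
whose fibres $S_t$, over all algebraically closed extensions of $k$, are Zariski
closed of dimension at most $j$. A $(-1)$-family is empty. The \emph{degree} of
$S_t$ is the sum of the degrees of its irreducible components. It is bounded
independently of $t$.

\begin{prop}\label{prop:counting}
Let $S$ be a $j$-family with fibres of degree at most $d$, and let
$Q\subset k[t,x]$ be finite. There is a $(j-1)$-family $S'\subset S$ such that the
following holds in every valued field. If $t\in K^N$ and $B\subset K^n$ is a ball
disjoint from $S'_t$, then $\{t\}\times(S_t\cap B)$ meets at most $d$ classes of
$\equiv_Q$.
\end{prop}

\begin{proof}
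The case $j=0$ is clear, so let $j\ge1$. Any finite subset of a ball lies in a
closed subball, so it is enough to consider closed balls. A finite union of
$(j-1)$-families is a $(j-1)$-family. By compactness, it therefore suffices to
prove the bound for a closed ball $B$ that is disjoint from $S'_t$ for \emph{every}
$(j-1)$-family $S'\subset S$.

Let $F$ be the algebraic closure of $k(t)$ in $K$. Then $B$ meets no closed subset
$W\subset S_t$ of dimension $<j$ defined over $F$. Indeed, the union of the
conjugates of $W$ over $k(t)$ is the fibre at $t$ of a closed subset of
$\A^N_k\times\A^n_k$. Intersecting this subset with $S$, and discarding the fibres
of dimension $j$, we get a $(j-1)$-family whose fibre at $t$ contains $W$.

Let $V$ be an irreducible component of $S_t$ that meets $B$. It is defined over
$F$, and hence $\dim V=j$. Choose $\pi$ as in Lemma \ref{lem:projection}. Then
$\pi|_V$ is dominant. For a nonzero $g\in F[u_1,\dots,u_j]$, the set
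$V\cap\{g\circ\pi=0\}$ has dimension $<j$, so it misses $B$. Thus $g$ has no zero on
the ball $\pi(B)=\pi(V\cap B)$. Restricting $g$ to lines and factoring it, we see
that its leading term is constant on $\pi(B)$.

Fix $u'\in\pi(B)$. Its coordinates are algebraically independent over $F$, so
$V\cap\pi^{-1}(u')$ is finite. By B\'ezout's theorem it has at most $\deg V$
points. Let $y\in V\cap B$. Apply Lemma \ref{lem:extension} to $a=\pi(y)$ and
$a'=u'$. For $G$ take the equations of $V$, the components of $\pi(Y)-X$, and the
polynomials $g(t,Y)$, $g\in Q$. We obtain $y'\in V\cap\pi^{-1}(u')$ with
$(t,y)\equiv_Q(t,y')$. Hence $V\cap B$ contributes at most $\deg V$ classes, and it
remains to sum over $V$.
\end{proof}

\subsection{Nearest points}

The following argument by coarsening is of a kind used in \cite{HL}.

\begin{lemma}\label{lem:nearest}
Let $V\subset K^n$ be Zariski closed, let $B$ be a ball, and let $Q\subset K[x]$ be
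finite. Suppose that $\equiv_Q$ has finitely many classes on $V\cap B$, and let $Y$
be one of them. Then every $z\in B$ has a nearest point in $Y$.
\end{lemma}

\begin{proof}
Replacing $B$ by a subball that contains $z$ and meets $Y$, we may suppose that $B$
is closed. Let $y_1,\dots,y_e$ represent the classes on $V\cap B$, with $y_1\in Y$.

Suppose that the definable set $E=\{|y-z|;\,y\in Y\}$ has no minimum. As $Y$ is
closed in the valuation topology, $E$ has an infimum $\gamma_0\in|K^*|$. In an
elementary extension $K_1$ of $K$ there is $y\in Y(K_1)$ such that
$\gamma_0<|y-z|<\gamma$ for all $\gamma\in|K^*|$ with $\gamma>\gamma_0$. Since
$|K^*|$ is divisible, it meets the convex subgroup generated by $|y-z|/\gamma_0$
trivially. Coarsening $K_1$ by this subgroup we obtain another extension $K_2$ of
$K$, which is again elementary.

In $K_2$ the point $y$ still lies in $V\cap B$, so $y\equiv_Qy_i$ for some $i$.
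This relation then holds in $K_1$, and hence $i=1$. Thus in $K_2$ we have $y\in Y$
and $|y-z|=\gamma_0$. Therefore $\gamma_0\in E$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}. Part I}\label{sec:partI}

We first construct an adapted filtration for the product family. We may suppose
that $T\subset\A^N_k$ is closed and that $f_i\in k[t,x]$.

We define $j$-families $S_j$ by descending induction, starting with
$S_n=\A^N_k\times\A^n_k$. Suppose that $S_n\supset\dots\supset S_j$ are given. Let
$d_j\geq1$ bound the degrees of the fibres of $S_j$, and define $m_j$ by
\eqref{eq:depth}. Choose a finite set $P_j\subset k[t,x]$ that contains
$f_1,\dots,f_r$, and such that each of $S_j,\dots,S_n$ is a Boolean combination of
zero sets of elements of $P_j$. Let $S_{j-1}\subset S_j$ be the family given by
Proposition \ref{prop:counting} for $Q=P_j^{(m_j)}$. There is no circularity,
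because $m_j$ depends only on $d_j,\dots,d_n$.

Let $c(t,x)$ be the list consisting of the leading terms of
$f_1(t,x),\dots,f_r(t,x)$ and of the least $j$ such that $(t,x)\in S_j$. Fix
$t_0\in T(k)$ and $x_0\in\OO^n$, and let
\[
 B_0=\m^l\times(x_0+\m^n),\quad\text{coloured by }(\tau,x)\mapsto c(t_0,x).
\]

\begin{prop}\label{prop:adapted}
The sets $B_0\cap(K^l\times S_{j,t_0})$ form an adapted filtration of $B_0$, with
the integers $d_j$ chosen above.
\end{prop}

\begin{proof}
Let $B=B_1\times B_2\subset B_0$ be a ball, with $B_2\subset K^n$ disjoint from
$S_{j-1,t_0}$. On $B$ the colour of $(\tau,x)$ depends only on the class of
$(t_0,x)$ for $\equiv_{P_j}$. We claim that for points of $B$
\[
 (t_0,x)\equiv_{P_j^{(i)}}(t_0,x')\quad\Longrightarrow\quad
 (\tau,x)\sim_i(\tau',x').
\]
This follows by induction on $i$. Given a vector $(v_1,v_2)$, we answer with
$(v_1,v_2')$, where $v_2'\approx v_2$ comes from Corollary \ref{cor:plus}.

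By the choice of $S_{j-1}$, the set $S_{j,t_0}\cap B_2$ splits into at most $d_j$
classes $Y$ for $P_j^{(m_j)}$. The sets $B_1\times Y$ satisfy (A1) by the claim,
and (A2) by Lemma \ref{lem:nearest}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}. Part II}

We now compare the product family with the given one. Put $m=m_0$ and
$Q_i=P_0^{(i)}$. Let $g$ and $\nu$ be given by Proposition \ref{prop:holder} for
$Q_m$. Let $U$ be the set of nonsingular points of $T$ where $g\neq0$, and let
$q>\nu$ be a power of $p$. These choices do not depend on $K$, $t_0$ or $x_0$.

Let $t_0\in U(k)$. Denote by $B_0'$ the ball $B_0$ with the colouring
$(\tau,x)\mapsto c(t(\tau),x)$.

\begin{lemma}\label{lem:game}
Let $i\le m$, $(\tau,x)\in B_0$ and $(\tau,x')\in B_0'$. If
$(t_0,x)\equiv_{Q_i}(t(\tau),x')$, then $(\tau,x)\sim_i(\tau,x')$.
\end{lemma}

\begin{proof}
For $i=0$ this holds by the choice of $P_0$. Let $i>0$ and $\tau_1\in\m^l$. We have
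$|g(t(\tau))|=1$. By Proposition \ref{prop:holder} and \eqref{eq:frobenius}, there is
$x''$ such that
\[
 (t(\tau_1),x'')\equiv_{Q_i}(t(\tau),x')\equiv_{Q_i}(t_0,x),\qquad
 |x''-x'|\le|\tau_1-\tau|^{q/\nu}.
\]
Thus $|x''-x'|<|\tau_1-\tau|$ if $\tau_1\ne\tau$, and $x''=x'$ if $\tau_1=\tau$.

Suppose that one of two points $(\tau_1,x_1)\in B_0$, $(\tau_1,x_1')\in B_0'$ is
given. By Corollary \ref{cor:plus} we can choose the other one so that
\[
 x_1'-x''\approx x_1-x,\qquad (t_0,x_1)\equiv_{Q_{i-1}}(t(\tau_1),x_1').
\]
By induction $(\tau_1,x_1)\sim_{i-1}(\tau_1,x_1')$. The bound on $x''-x'$ gives
\[
 (\tau_1-\tau,\,x_1'-x')\approx(\tau_1-\tau,\,x_1-x).
\]
This verifies both conditions in the definition of $\sim_i$.
\end{proof}

By Lemma \ref{lem:game}, the point $(0,x_0)$ of $B_0$ is $\sim_m$-equivalent to the
point $(0,x_0)$ of $B_0'$. By Propositions \ref{prop:adapted} and
\ref{prop:criterion} there is a colour preserving risometry $B_0\to B_0'$. Let
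$\psi=(\psi_1,\psi_2):B_0'\to B_0$ be its inverse.

It remains to make this map commute with the projection to $\m^l$. Put
\[
 \Theta(\tau,x)=(\tau,\psi_2(\tau,x)),\qquad \theta(x)=\psi_2(0,x).
\]
Both maps have contracting displacement. By Lemma \ref{lem:onto} below, they are
risometries $B_0'\to B_0$ and $x_0+\m^n\to x_0+\m^n$ respectively. The colouring of
$B_0$ does not depend on $\tau$, so $\Theta$ preserves the colours, and
$c(t_0,\theta(x))=c(t_0,x)$. Hence
\[
 \Phi=\Theta^{-1}\circ(\id\times\theta):B_0\to B_0'
\]
is a colour preserving risometry that fixes $\tau$ and is the identity for
$\tau=0$.

We do this for one point $x_0$ in each residue class of $\OO^n$, and obtain $\Phi$
on $\m^l\times\OO^n$. Points in different residue classes are at distance $1$, and
the displacement of $\Phi$ has norm $<1$. So (i) holds for such pairs too. Finally,
(ii) is part of the preservation of colours. This proves Theorem \ref{thm:main}.
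\qed

\section{Stratification}

\subsection{Proof of Theorem \ref{thm:strat}}

We first note that, for $X\subset\A^n_k$, it suffices to check
\eqref{eq:intrinsic} for the coordinate functions. Indeed, any
$g\in\OO^h_{X,x_0}$ is regular on an \'etale neighbourhood of $x_0$. On the square
of this neighbourhood, the ideal of the diagonal is generated near $(x_0,x_0)$ by
the differences of the coordinates. So there is a linear form $L$ over $k$ such
that
\[
 |g(a)-g(a')-L(a-a')|<|a-a'|\quad\text{for all }a\ne a'\text{ in }X_{x_0}(K).
\]
We apply this to the pairs $a,a'$ and $\Psi_\tau(a),\Psi_{\tau'}(a')$, and the
assertion follows.

We define the filtration by descending induction. Suppose that
$X^d\supset\dots\supset X^j$ are defined, with $\dim X^j\le j$. Call a closed point
of $X^j$ \emph{good} if $X^j$ is nonsingular of dimension $j$ there, and
$X^d\supset\dots\supset X^j$ is trivial along $X^j$ there. Let $X^{j-1}$ be the
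Zariski closure of the set of closed points of $X^j$ that are not good. This
involves no choice, and (i) and (ii) hold by construction.

We must check that $\dim X^{j-1}<j$. We may suppose that $X\subset\A^n_k$. Let $Z$
be a $j$-dimensional component of $X^j$. Since $k$ is perfect, some coordinate
projection $\A^n_k\to T=\A^j_k$ is generically \'etale on $Z$. Regard the equations
of $X^j,\dots,X^d$ as a family over $T$, and apply Theorem \ref{thm:main}. A general
closed point of $Z$ lies over some $t_0\in U(k)$, and $X^j\to T$ is \'etale at this
point. Then $s=t-t_0$ and
\[
 \Psi_\tau(t_0,x)=(t_0+\tau^q,\Psi(\tau,x))
\]
satisfy Definition \ref{def:trivial}. Indeed, \eqref{eq:intrinsic} holds for the
coordinates $x$ by Theorem \ref{thm:main}(i), and for the coordinates $t$ because
$q>1$. So a general point of $Z$ is good, as required.

For (iii) we also use descending induction on $j$. Smooth maps are open, so taking
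preimages commutes with Zariski closure. It is thus enough to show that a closed
point of $\rho^{-1}(X^j)$ is good if and only if its image is. Definition
\ref{def:trivial} involves only henselian local rings, so we may suppose that
$Y=X\times\A^1_k$. Let $z$ be the coordinate on $\A^1_k$, and consider the point
$(x_0,0)$.

If $x_0$ is good, take the functions $(s,z)$ and the maps
$(a,0)\mapsto(\Psi_\tau(a),\tau_{j+1}^q)$. Conversely, suppose that $(x_0,0)$ is
good, with functions $s_1,\dots,s_{j+1}$. One of them, say $s_{j+1}$, has nonzero
derivative in $z$ at this point. Then the germ $\{s_{j+1}=0\}$ is \'etale over $X$,
and the restriction of the trivialization to $\tau_{j+1}=0$ shows that $x_0$ is
good. \qed

\subsection{Examples}

The first example shows that the base change is necessary, and that $q$ cannot be
bounded in terms of $n$ and $p$.

\begin{example}
Let $f=z^e-ty^e$, where $e>1$ is a power of $p$. The fibre over $t\in\OO$ is the
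line $z=t^{1/e}y$. A point $(y,z)$ of the fibre over $t_0$ is at distance
$|y||\tau|^{q/e}$ from the fibre over $t_0+\tau^q$. Letting $\tau\to0$, we see that a
Lipschitz trivialization can exist only if $q\ge e$. This holds for every $t_0$.

Let $e=p$. At every nonsingular point of the surface $f=0$ the tangent plane is
$dt=0$, so Whitney's condition (a) fails all along the $t$-axis. Moreover, take a
point of the surface with $|t|\le1$ and $0<|y|<1$, and rescale around it by a factor
$\lambda$ with $\lambda^{p-1}=y^p$. In the new coordinates $(t_1,y_1,z_1)$ the
reduction of the surface is $z_1^p-\bar t\,y_1^p=t_1$, where $\bar t$ is the residue
of $t$. This is not a union of planes. So the almost linear graphs of
characteristic zero are not available.
\end{example}

The second example is of the kind found by Abhyankar \cite{Abhyankar}. It shows
that generic linear Zariski equisingularity, which is the hypothesis used over
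$\C$ in \cite{PP}, does not imply the conclusion of Theorem \ref{thm:main}.

\begin{example}
Let $f=y^{p+1}+tx^py^p+x^{p^3}$, and let $X_t$ be its zero set for fixed $t$. Then
$f'_x=0$ and $f'_y=y^p$. For every transverse projection $(x,y)\mapsto x-by$, the
critical locus on $f=0$ is the $t$-axis. So the discriminant is a unit times a
power of the coordinate.

Suppose that $\Phi$ exists for $t_0=0$. For $0\ne t\in\m$ it gives a risometry
$\varphi$ of $\OO^2$ taking $X_t$ to $X_0$. For small $x\neq0$, the polynomial $f$
has one root $y$ with $|y|=|t||x|^p$ and $p$ smaller roots. So $X_t$ has a vertical
chord of length $|t||x|^p$ within distance $|x|$ of the origin. Hence $X_0$ has a
chord with the same leading term within distance $|x|$ of $\varphi(0)$.

If $\varphi(0)\ne0$, this is impossible for small $x$, since $X_0$ is nonsingular
there with horizontal tangent. If $\varphi(0)=0$, both ends of the chord satisfy
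$|y|\le|x|^{p^3/(p+1)}$. For small $x$ this is less than $|t||x|^p$, again a
contradiction.
\end{example}

\section{Moduli of plane curves}

In this section we prove Theorem \ref{thm:moduli}. The contacts between the sheets
of a wildly ramified branch fix the scale of its parameter, and two tangent
branches allow us to compare their scales. This is reminiscent of the invariant of
Henry and Parusi\'nski \cite{HP} for complex functions of two variables, but here it
occurs for sets.

Put $a(v)=v^p+v^{p+1}$. We shall use the identity
\begin{equation}\label{eq:identity}
 a(w)-a(v)=(w-v)\bigl((w-v)^{p-1}(1+w)+v^p\bigr).
\end{equation}
For small $v\ne w$, the equality $a(v)=a(w)$ implies $|w-v|<|v|$. On the other hand
$v^M=w^M$ implies $|w-v|=|v|$, since $M$ is prime to $p$. So the parameterizations
\eqref{eq:branch} are injective near $0$.

Let $\varphi:(X_\lambda,0)\to(X_{\lambda'},0)$ be semialgebraic and bi-Lipschitz. A
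semialgebraic subset of $K$ either contains or misses a punctured neighbourhood of
$0$. So $\varphi$ maps the germ of each branch $C_\mu$ into a single branch
$C_{\mu'}$. Write $\varphi(\gamma_\mu(v))=\gamma_{\mu'}(h(v))$. The function $h$ is
semialgebraic and injective near $0$. Since $|\gamma_\mu(v)|=|\mu||v|^p$ for small
$v$, the ratio $|h(v)|/|v|$ is bounded above and below by positive constants.

\begin{lemma}\label{lem:analytic}
Near $0$, the function $h$ is a convergent power series $\alpha v+\cdots$ with
$\alpha\ne0$.
\end{lemma}

\begin{proof}
The graph of $h$ is semialgebraic with empty interior, so it lies in an algebraic
curve. Normalization parameterizes each branch of this curve at the origin by
convergent series $(A(s),B(s))$, not both $p$-th powers, and injectively for small
$s$. Along a branch, the absolute value of a polynomial has the form $|c||s|^e$ for
small $s$. So a small punctured branch either lies in the graph or misses it. At
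least one branch lies in the graph, and we fix such a branch.

Since $h$ is an injective function, $A$ and $B$ are injective near $0$. Write
$A=A_1^{p^i}$ with $A_1'\not\equiv0$. By Weierstrass preparation, a general small
value of $A_1$ is taken at $\ord A_1$ points. Hence $\ord A_1=1$. Similarly
$B=B_1^{p^j}$ with $\ord B_1=1$. The bounds on $|h(v)|/|v|$ give $i=j$, and
therefore $i=j=0$. Thus $h=B\circ A^{-1}$.
\end{proof}

\begin{lemma}\label{lem:alpha}
We have $\alpha=1$.
\end{lemma}

\begin{proof}
For small $v\neq0$, the Newton polygon shows that the equation
\[
 \eta^{p-1}(1+v+\eta)+v^p=0
\]
has a root with $|\eta|=|v|^{p/(p-1)}$. Then $\eta^{p-1}=-v^p(1+o(1))$ as $v\to0$.
Put $w=v+\eta$. By \eqref{eq:identity} we have $a(w)=a(v)$, so
$|\gamma_\mu(w)-\gamma_\mu(v)|\le|v|^M$. As $\varphi$ is Lipschitz,
\[
 |a(h(w))-a(h(v))|=O(|v|^M).
\]
By Lemma \ref{lem:analytic}, $h(w)-h(v)=\alpha\eta(1+o(1))$. So \eqref{eq:identity}
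gives
\[
 a(h(w))-a(h(v))=\alpha\eta v^p\bigl(\alpha^p-\alpha^{p-1}+o(1)\bigr).
\]
Since $|\eta v^p|\ge|v|^{p+2}$ and $M>p+2$, we get $\alpha^p=\alpha^{p-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
By Lemma \ref{lem:analytic}, $\varphi$ maps each branch germ onto a branch germ. So it
maps $C_1$ to $C_{\mu_1}$ and $C_\lambda$ to $C_{\mu_2}$, where
$\{\mu_1,\mu_2\}=\{1,\lambda'\}$.

For small $x\neq0$ choose small $v_1,v_2$ with $a(v_1)=\lambda a(v_2)=x$. The distance
between $\gamma_1(v_1)$ and $\gamma_\lambda(v_2)$ is $O(|x|^{M/p})=o(|x|)$. By Lemma
\ref{lem:alpha}, the first coordinates of their images are $\mu_1x(1+o(1))$ and
$\mu_2\lambda^{-1}x(1+o(1))$. Hence $\mu_2/\mu_1=\lambda$, that is,
$\lambda'=\lambda^{\pm1}$.
\end{proof}

\section{Criterion for the existence of risometries}\label{sec:criterion}

It remains to prove Proposition \ref{prop:criterion}. This section is purely metric
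and relies only on subsection \ref{ss:risometries}. We suppose that $K$ is
spherically complete. We begin with a standard consequence of the ultrametric fixed
point theorem of Prie\ss-Crampe \cite{PC}.

\begin{lemma}\label{lem:onto}
Let $B'$ be a translate of a ball $B$. Every map $\varphi:B\to B'$ with contracting
displacement $\delta$ is bijective, and hence a risometry.
\end{lemma}

\begin{proof}
The map preserves distances, so it is injective. Let $z'\in B'$. Then
$g(z)=z'-\delta(z)$ is a contracting map $B\to B$, and we need a fixed point of $g$.
Put $B_z=\{w;\,|w-z|\le|g(z)-z|\}$. If $w\in B_z$, then $B_w\subset B_z$. So by
spherical completeness and Zorn's lemma some $B_z$ is minimal. If $g(z)\ne z$, then
$B_{g(z)}\subset B_z\setminus\{z\}$. Hence $g(z)=z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
We prove the following statement by descending induction on $j$. The proposition is
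the case $j=0$.
\begin{itemize}
\item[$(*_j)$] Let $B\subset B_0$ be a ball disjoint from $S_{j-1}$, and let $B'$ be a
coloured translate of $B$. If some point of $B$ is $\sim_{m_j}$-equivalent to a point
of $B'$, then there is a colour preserving risometry $B\to B'$.
\end{itemize}
Statement $(*_{n+1})$ is empty, since $S_n=B_0$. Assume $(*_{j+1})$. Put
$m=m_{j+1}$, $d=d_j$ and $V=S_j\cap B$. If $V=\emptyset$, then $(*_{j+1})$ applies.
So we suppose that $V\neq\emptyset$ and proceed in three steps.

\medskip\noindent\textbf{1. Stabilization.}
The relations $\sim_{m+1},\dots,\sim_{m+d+1}$ define $d+1$ successively finer
partitions of $V$. By (A1), each has at most $d$ classes. Hence there is $i$, with
$m+1\le i\le m+d$, such that $\sim_i$ and $\sim_{i+1}$ agree on $V$.

Since $i+2\le m_j$, every point of $B'$ is $\sim_{i+1}$-equivalent to a point of $B$,
and conversely. It follows that
\begin{equation}\label{eq:stable}
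 y\in V,\quad y'\in B',\quad y\sim_iy'\quad\Longrightarrow\quad y\sim_{i+1}y'.
\end{equation}
Indeed, choose $y_1\in B$ with $y_1\sim_{i+1}y'$. Then $y_1$ has the colour of $y$, so
it lies in $V$. As $y_1\sim_iy$, we get $y_1\sim_{i+1}y$.

Let $Y\subset V$ be a class of $\sim_i$, and let $Y'$ be the set of points of $B'$ that
are $\sim_i$-equivalent to those of $Y$. Then $Y'\ne\emptyset$. We claim that every
$z'\in B'$ has a nearest point in $Y'$. Choose $z\in B$ with $z\sim_{i+1}z'$. By the
definition of $\sim_{i+1}$,
\[
 \{|y'-z'|;\,y'\in Y'\}=\{|y-z|;\,y\in Y\}.
\]
The right-hand side has a minimum, because $Y$ is a finite union of sets that satisfy
(A2). This proves the claim.

\medskip\noindent\textbf{2. Construction on $V$.}
Consider the maps $\varphi:A\to B'$, $A\subset V$, that have contracting displacement
$\delta$ and satisfy $a\sim_i\varphi(a)$ for all $a\in A$. By Zorn's lemma there is a
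maximal one, and by Step 1 its domain $A$ is nonempty.

Suppose that $y\in V\setminus A$, and let $Y$ be its class. For $a\in A$ put
\[
 D_a=\{z'\in B';\ |z'-y-\delta(a)|<|y-a|\}.
\]
This is the ball of all $z'$ with $z'-\varphi(a)\approx y-a$. By \eqref{eq:stable} we
have $a\sim_{i+1}\varphi(a)$, so $D_a$ meets $Y'$. For $a\ne b$ in $A$,
\[
 |\delta(a)-\delta(b)|<|a-b|\le\max\{|y-a|,|y-b|\}.
\]
So the balls $D_a$ form a chain, and they have a common point $z'$. Let $y'$ be a point
of $Y'$ nearest to $z'$. Each $D_a$ contains $z'$ and meets $Y'$, so it contains $y'$.
Thus $\varphi(y)=y'$ extends $\varphi$, contrary to maximality. Hence $A=V$.

\medskip\noindent\textbf{3. Extension to $B$.}
By (A2), every $z\in B\setminus V$ has a nearest point $y\in V$. The open ball with
center $z$ and radius $|z-y|$ is the largest ball around $z$ that misses $V$. These
balls partition $B\setminus V$.

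For each such ball $D$ fix $z\in D$ and a nearest point $y=y_D\in V$, and let $r_D=|z-y|$.
Since $y\sim_{m+1}\varphi(y)$, there is $z'\in B'$ with $z\sim_mz'$ and
$z'-\varphi(y)\approx z-y$. By $(*_{j+1})$ there is a colour preserving risometry from
$D$ onto the open ball with center $z'$ and radius $r_D$. We use it to define $\varphi$
on $D$. Then
\begin{equation}\label{eq:hanging}
 |\delta(w)-\delta(y_D)|<r_D=|w-y_D|\quad\text{for all }w\in D.
\end{equation}

The map $\varphi:B\to B'$ so obtained preserves the colours, and $\delta$ is contracting
on $V$ and on each $D$. Let $w_1\in D$ and $w_2\in B\setminus D$. Put $y_1=y_D$. Put
$y_2=w_2$ if $w_2\in V$, and $y_2=y_E$ if $w_2$ lies in another ball $E$ of the
partition. Then $|w_1-y_1|$ and $|w_2-y_2|$ are at most $|w_1-w_2|$, and hence so is
$|y_1-y_2|$. By \eqref{eq:hanging} and Step 2, each of
\[
 \delta(w_1)-\delta(y_1),\qquad\delta(y_1)-\delta(y_2),\qquad\delta(y_2)-\delta(w_2)
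\]
has norm less than $|w_1-w_2|$. So $\delta$ is contracting on $B$, and $\varphi$ is a
risometry by Lemma \ref{lem:onto}. This proves $(*_j)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abhyankar} S.~S. Abhyankar, \emph{Remarks on equisingularity},
Amer. J. Math. 90 (1968), 108--144.

\bibitem{BWH} D. Bradley-Williams and I. Halupczok,
\emph{Riso-stratifications and a tree invariant}, arXiv:2206.03438.

\bibitem{Campillo} A. Campillo, \emph{Algebroid curves in positive characteristic},
Lecture Notes in Math. 813, Springer, 1980.

\bibitem{CGL} A. Campillo, G.-M. Greuel and C. Lossen,
\emph{Equisingular deformations of plane curves in arbitrary characteristic},
Compos. Math. 143 (2007), 829--882.

\bibitem{Greuel} G.-M. Greuel, \emph{Equisingular and equinormalizable deformations
of isolated non-normal singularities}, arXiv:1702.05505.

\bibitem{Halupczok} I. Halupczok, \emph{Non-Archimedean Whitney stratifications},
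Proc. Lond. Math. Soc. 109 (2014), 1304--1362.

\bibitem{HY} I. Halupczok and Y. Yin, \emph{Lipschitz stratifications in
power-bounded o-minimal fields}, J. Eur. Math. Soc. 20 (2018), 2717--2767.

\bibitem{HHM} D. Haskell, E. Hrushovski and D. Macpherson, \emph{Stable domination
and independence in algebraically closed valued fields}, arXiv:math/0511310.

\bibitem{HP} J.-P. Henry and A. Parusi\'nski, \emph{Existence of moduli for
bi-Lipschitz equivalence of analytic functions}, Compositio Math. 136 (2003),
217--235.

\bibitem{HK} E. Hrushovski and D. Kazhdan, \emph{Integration in valued fields},
in Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006,
261--405.

\bibitem{HL} E. Hrushovski and F. Loeser, \emph{Non-archimedean tame topology and
stably dominated types}, Ann. of Math. Stud. 192, Princeton Univ. Press, 2016.

\bibitem{Monreal} V. Monreal, \emph{Functorial stratifications of singularities in
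characteristic 0}, arXiv:2606.12554.

\bibitem{Mostowski} T. Mostowski, \emph{Lipschitz equisingularity},
Dissertationes Math. 243 (1985).

\bibitem{PP} A. Parusi\'nski and L. P\u aunescu, \emph{Lipschitz stratification of
complex hypersurfaces in codimension 2}, arXiv:1909.00296.

\bibitem{PT} F. Pham and B. Teissier, \emph{Fractions lipschitziennes d'une alg\`ebre
analytique complexe et saturation de Zariski}, Centre de Math\'ematiques de
l'\'Ecole Polytechnique, 1969.

\bibitem{PC} S. Prie\ss-Crampe, \emph{Der Banachsche Fixpunktsatz f\"ur
ultrametrische R\"aume}, Results Math. 18 (1990), 178--186.

\bibitem{SS} L. Siebenmann and D. Sullivan, \emph{On complexes that are Lipschitz
manifolds}, in Geometric topology, Academic Press, 1979, 503--525.

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks project},
\url{https://stacks.math.columbia.edu}.

\bibitem{Temkin} M. Temkin, \emph{Metric uniformization of morphisms of Berkovich
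curves}, arXiv:1410.6892.

\bibitem{Valette} G. Valette, \emph{Lipschitz triangulations},
Illinois J. Math. 49 (2005), 953--979.

\bibitem{Yin} Y. Yin, \emph{Quantifier elimination and minimality conditions in
algebraically closed valued fields}, arXiv:1006.1393.

\bibitem{Zariski} O. Zariski, \emph{Foundations of a general theory of
equisingularity on $r$-dimensional algebroid and algebraic varieties, of embedding
dimension $r+1$}, Amer. J. Math. 101 (1979), 453--514.

\end{thebibliography}

\end{document}
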